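\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}

\begin{document}

\title{Entropy, dimension and Lyapunov exponents without a time direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider stationary solutions of a smooth finite-range equation on $\Z^d$
whose linearization has positive Fuglede--Kadison determinant. The equation
need not define an evolution in any direction. Along every direction of $\R^d$,
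rational or not, we prove a Ledrappier--Young entropy formula. We also prove the
analogue of the Eckmann--Ruelle conjecture: the dimension per unit area exists
when the Lyapunov distribution, which may be continuous, has no atom at zero.
For nonlinear recursions this characterizes the measures which satisfy the
Lind--Schmidt--Ward formula. The proofs use subadditivity of determinants and
of information in place of Oseledets' theorem.
\end{abstract}

\maketitle

\section{Introduction}

Lyapunov exponents owe much of their importance to their relations with entropy
and dimension, which Eckmann and Ruelle~\cite{ER85} placed at the centre of the
ergodic theory of chaos. For a diffeomorphism of a compact manifold, Ledrappier
and Young~\cite{LY85} showed that entropy is the sum of the positive exponents,
weighted by partial dimensions. Barreira, Pesin and Schmeling~\cite{BPS99} then
proved the Eckmann--Ruelle conjecture: without zero exponents, the dimension
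exists and is the sum of all the partial dimensions. See \cite{QX08,S10} for
endomorphisms and \cite{T26} for recent work in low regularity.

Ruelle~\cite{R82a} began to extend the theory to infinite dimension, with a view
to turbulence. That line of work, which includes \cite{LS13,BY17}, assumes that
the derivative is compact or quasi-compact. In an infinitely extended medium it
is neither, and one expects a density of exponents~\cite{R82b}. Gou\"ezel and
Karlsson~\cite{GK20} obtained a multiplicative ergodic theorem for bounded
invertible operators with no compactness, and recalled that Oseledets
regularity is false in that generality. Bowen, Hayes and Lin~\cite{BHL21}
constructed a continuous Lyapunov distribution in the presence of a trace. These
theorems are linear, and do not address entropy or dimension. For extended
systems those quantities have mostly been studied
heuristically~\cite{G89,LPT97}; the entropy of a dilute gas of hard
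spheres~\cite{SC82} is a notable exception.

Seen in space-time, such a system is a set of solutions of a local equation, and
nothing singles out the time axis. In other directions there is generally no
evolution, and hence no cocycle. For linear equations on a torus this is no
obstacle: the entropy is a logarithmic Mahler measure~\cite{LSW90}, or the
logarithm of a Fuglede--Kadison determinant~\cite{D06,LT14}. We show that the
theorems of \cite{LY85} and \cite{BPS99} have counterparts for nonlinear
equations in this generality, for every invariant measure and every direction.

The exponents are defined in Paragraph~\ref{ss:exp}. The main theorems are
stated in Paragraph~\ref{ss:main} and proved in Section~\ref{sec:main}, after
the preparations of Sections~\ref{sec:det}--\ref{sec:partial}. The applications
in Paragraph~\ref{ss:app} are proved in Section~\ref{sec:rec}.

\subsection{Lattice equations and their exponents}\label{ss:exp}

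Let $S\subset\Z^d$ be finite and let $f:(\R^k)^S\to\R^k$ be of class
$C^{1+\alpha}$, with $0<\alpha\le1$. Let $X=(X_i)_{i\in\Z^d}$ be a stationary
random field with values in a bounded subset of $\R^k$, such that almost surely
\begin{equation}\label{eq:eq}
 f\big((X_{i+j})_{j\in S}\big)=0\qquad\text{for all }i\in\Z^d.
\end{equation}
Ergodicity is not required. Let $h$ be the Kolmogorov--Sinai entropy of the
$\Z^d$-shift on $X$. For $\xi\in\R^d$, the twisted linearization
of~\eqref{eq:eq} is the random operator on $\ell^2(\Z^d,\R^k)$ given by
\[
 (D_\xi v)_i=\sum_{j\in S}e^{\langle\xi,j\rangle}\,\partial_jf(X_{i+S})\,v_{i+j}.
\]
Write $D=D_0$. The logarithm of the Fuglede--Kadison determinant of $D_\xi$ is
\[
 N(\xi)=\inf_{\nu>0}N_\nu(\xi),\qquad
 N_\nu(\xi)=\tfrac12\,\E\tr\big[\log(\nu+D_\xi D_\xi^*)\big]_{00}.
\]
\emph{We assume throughout that $N(0)>-\infty$.} Then $N$ is finite and convex,
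by Lemma~\ref{lem:convex}. Fix a unit vector $u\in\R^d$ and put
\[
 \Lambda(\theta)=N(\theta u),\qquad \rho=\rho_u=\Lambda''.
\]
The finite measure $\rho$ on $\R$ is the \emph{Lyapunov distribution in the
direction $u$}.

To explain the name, take $d=u=1$ and an ergodic solution of $X_{i+1}=F(X_i)$
with exponents $\lambda_1,\dots,\lambda_k$. Thouless' formula gives
$\Lambda(\theta)=\sum\max(\theta,\lambda_j)$, so $\rho$ counts the finite
exponents; compare~\cite{D11}. For a linear equation, $N$ is the Ronkin function
of its symbol~\cite{PR04}. For coupled map lattices it corresponds to the
entropy potential of Lepri, Politi and Torcini~\cite{LPT97}. These
interpretations will not be used in the proofs.

\subsection{Partial entropies and partial dimensions}\label{ss:main}

Identify $\R^d$ with $u^\perp\times\R$, and call the last coordinate $t$
\emph{time} for convenience. Place the site $i$ at $i+\omega$, where $\omega$ is
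independent of $X$ and uniform in $[0,1)^d$. The law of the field is then
invariant under all translations of $\R^d$. All entropies are conditional on
$\omega$. The letter $Q$ denotes a cube in $u^\perp$ whose side tends to
infinity, and $|Q|$ its area ($|Q|=1$ if $d=1$).

Let $\eta_m(s)$ be the limit of $|Q|^{-1}$ times the Shannon entropy of the
family $\lfloor e^sX_i\rfloor$, where $i$ runs over the sites in
$Q\times[-m,m]$. The upper \emph{dimension per unit area across $u$} is
\[
 \overline{\dim}_u=\lim_{m\to\infty}\limsup_{s\to\infty}\frac{\eta_m(s)}s,
\]
and $\underline{\dim}_u$ is defined with $\liminf$.

For conditional quantities it is easier to use noisy measurements than
partitions. A \emph{profile} is a function $p:\R\to[-\infty,\infty)$. It stands
for the measurement of every site of time $t$ with an independent Gaussian error
of size $e^{-p(t)}$, nothing being measured where $p=-\infty$. Let $H(r\mid p)$
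be the information per unit area which the measurement $r$ adds to the
measurement $p$; Section~\ref{sec:info} has the details. We use three families
of profiles, equal to $-\infty$ where they are not specified:
\[
 P^m_s=s\ \text{ on }[-m,m],\qquad J^q_\tau=q\ \text{ on }[0,\tau],\qquad
 R^\theta_\tau(t)=\theta(\tau-t)\ \text{ on }(-\infty,\tau].
\]
To know $R_0^\theta$ is to know the past with an error decaying at the
exponential rate $\theta>0$. This replaces conditioning on a strong unstable
manifold. The \emph{partial entropy} and \emph{partial dimension} at rate
$\theta$ are
\[
 g^+(\theta)=H(R^\theta_1\mid R^\theta_0),\qquad
 \delta^+(\theta)=\lim_{m\to\infty}\lim_{s\to\infty}\frac1sH(P^m_s\mid R_0^\theta).
\]
We say that $\delta^+(\theta)$ exists if $\liminf_s$ and $\limsup_s$ lead to the
same value. Replacing $u$ by $-u$ defines $g^-$ and $\delta^-$.

\begin{thm}\label{thm:LY}
For every direction $u$ there are a measure $\gamma$ on $\R\setminus\{0\}$ with
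$0\le\gamma\le\rho$, and numbers $h^+,h^-\ge0$, with the following properties.
If $\theta>0$ and $\pm\theta$ is not an atom of $\rho$, then
$\delta^\pm(\theta)$ exists and
\[
 \delta^\pm(\theta)=\gamma\{\pm\lambda>\theta\},\qquad
 g^\pm(\theta)=h^\pm+\int_{\pm\lambda>\theta}|\lambda|\dd\gamma(\lambda).
\]
The entropy is finite, and
\begin{equation}\label{eq:LY}
 h=h^++\int_{\lambda>0}\lambda\dd\gamma(\lambda)
  =h^-+\int_{\lambda<0}|\lambda|\dd\gamma(\lambda).
\end{equation}
\end{thm}

The term $h^+$ is the entropy which no exponentially precise knowledge of the
past removes. It plays the role of the folding entropy of an endomorphism. It
vanishes when each site is a Lipschitz function of finitely many earlier ones
(Lemma~\ref{lem:fold}).

\begin{thm}\label{thm:ER}
With the same measure $\gamma$,
\[
 \gamma(\R\setminus\{0\})\le\underline{\dim}_u\le\overline{\dim}_u
 \le\gamma(\R\setminus\{0\})+\rho\{0\}.
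\]
In particular, if $\rho\{0\}=0$, the dimension per unit area exists and is the
sum of the unstable dimension $\delta^+(0+)$ and the stable dimension
$\delta^-(0+)$.
\end{thm}

\begin{rem}
No gap in the spectrum is needed: $0$ may lie in the interior of the support of
$\rho$. The term $\rho\{0\}$ cannot be dropped, since the equation $X_{i+1}=X_i$
allows any bounded law for $X_0$. Our dimensions are information dimensions, so
for $d=1$ the theorems are averaged forms of the classical pointwise results.
\end{rem}

\subsection{Applications}\label{ss:app}

Call~\eqref{eq:eq} a \emph{recursion} if it reads
$X_i-F((X_{i+j})_{j\in S'})=0$ and the set $\mathcal C$ of directions $u$ with
$\langle u,j\rangle<0$ for all $j\in S'$ is nonempty. Every finite-range coupled
map lattice is a recursion, whatever its coupling strength and critical points.

\begin{cor}\label{cor:LSW}
For a recursion the assumption $N(0)>-\infty$ is automatic, and
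\[
 h\le N(0)=\int\lambda^+\dd\rho_u\qquad\text{for all }u\in\mathcal C.
\]
The equality $h=N(0)$ holds if and only if the unstable dimension is full, that
is $\delta^+(0+)=\rho_u(0,\infty)$, for one $u\in\mathcal C$. It is then full
for every $u\in\mathcal C$.
\end{cor}

The equality $h=N(0)$ has the form of the Lind--Schmidt--Ward formula, and for
$d=1$ it is Pesin's formula. Full unstable dimension is the analogue of the
Sinai--Ruelle--Bowen property, which therefore does not depend on the choice of
a time direction in $\mathcal C$. We also get a Kaplan--Yorke inequality.

\begin{cor}\label{cor:KY}
For a recursion and $u\in\mathcal C$, let $\lambda(v)$, $0<v<\rho(\R)$, be the
nonincreasing function with distribution $\rho$. Then
$\overline{\dim}_u\le\sup\{v:\int_0^v\lambda(v')\dd v'\ge0\}$.
\end{cor}

The last application takes $u$ in a spatial direction. It concerns the signal
that an extended system produces at a fixed place, a question discussed
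in~\cite{G89,OHK00}.

\begin{cor}\label{cor:signal}
Let $X_{n+1,j}=F(X_{n,j})+\kappa(X_{n,j-1}+X_{n,j+1})$ with $\kappa\ne0$, and
let $u$ point along the $j$-axis, so that $\dim_u$ is the dimension per time
step of the signal recorded at a large finite block of sites. If $h>0$ then
$\underline{\dim}_u>0$. If $\rho_u\{0\}=0$, this dimension exists, and it is
positive exactly when $h>0$.
\end{cor}

The comparison of dimensions with differences of partial entropies in
Section~\ref{sec:main} follows the plan of~\cite{LY85}. The use of a positive
determinant to control a linearized equation over successive scales has a
precedent in free probability, in the work of Jung~\cite{J16}. The main new step
is Proposition~\ref{prop:line}, which takes the place of Lyapunov charts.

\section{Subadditive determinants}\label{sec:det}

Fix $w=1+\max_{j\in S}|j|$. A function of time is identified with the diagonal
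matrix it defines on the sites. For a quantity depending on $Q$, we write $\Av$
for the limit of $|Q|^{-1}$ times its expectation.

Let $K$ be a bounded interval. The \emph{equations of $K$} are the rows of $D$
at those sites $i$ of $Q\times K$ for which $i+S$ lies in $Q\times\R$. Let $p$
be a bounded Borel function on the $w$-neighbourhood of $K$. Let $\nu$, the
\emph{noise}, be a Borel function on $K$ lying between two positive constants.
With $D$ restricted to the equations of $K$, set
\[
 D_p=e^pDe^{-p},\qquad Z_p(K,\nu)=\tfrac12\Av\log\det(\nu+D_pD_p^*).
\]
This limit exists. Indeed the spectra lie in a fixed compact subset of
$(0,\infty)$, so we may approximate $\log$ by polynomials; the expected trace of
a power, per unit area, converges by stationarity and finite range. If $p$ is
affine with slope $-\theta$, then $D_p$ consists of rows of $D_{\theta u}$, and
we write $Z_\theta$ for $Z_p$. For constant $\nu$, the same approximation gives
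\begin{equation}\label{eq:Nnu}
 N_\nu(\theta u)=\lim_{\ell\to\infty}\frac{Z_\theta([0,\ell],\nu)}\ell,\qquad
 N_\nu(\xi)=\lim_B\frac{\E\log\det(\nu+D_\xi D_\xi^*)_B}{2|B|},
\end{equation}
where the subscript denotes compression to a large cube $B\subset\Z^d$.

\begin{lem}\label{lem:convex}
The function $N$ is finite and convex, and $\rho$ is a finite measure.
\end{lem}
\begin{proof}
Each minor of $D_\xi$ is a minor of $D$ times the exponential of a linear form
in $\xi$. By the Cauchy--Binet formula, the last determinant in~\eqref{eq:Nnu}
is a nonnegative combination of such exponentials, so its logarithm is convex.
Hence $N_\nu$ and the decreasing limit $N$ are convex. The norm of $D_\xi$ gives
$N(\xi)\le C+kw|\xi|$, and $2N(0)\le N(\xi)+N(-\xi)$ shows that $N$ is finite.
The linear upper bound then bounds $\Lambda'$.
\end{proof}

For a positive definite block matrix $G$, the Schur complement is the quadratic
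form $x\mapsto\min_y\langle(x,y),G(x,y)\rangle$. Its determinant is $\det G$
divided by the determinant of the $y$-block. It increases with $G$, and
decreases when more variables $y$ are allowed. In particular $Z_p(K,\nu)$ is
subadditive when $K$ is cut into subintervals; this is Fischer's inequality.

\begin{lem}\label{lem:Z}
\begin{enumerate}
\item For intervals $K\subset\tilde K$, with $K$ possibly empty, and any noise,
\[
 Z_\theta(\tilde K,\nu)-Z_\theta(K,\nu)\ge(|\tilde K|-|K|)\,\Lambda(\theta).
\]
\item The limit $z_\theta(\ell)$ of $Z_\theta([0,\ell],\nu)$ as the constant
$\nu$ decreases to $0$ is finite, and
$z_\theta(\ell)=\ell\Lambda(\theta)+o(\ell)$.
\item Let $p=\min(p_1,p_2)$, with $p_i$ affine of slope $-\theta_i$. Cut $K$
into intervals $K_1,K_2$ with $p=p_i$ on $K_i$. Then
$Z_p(K,\nu)\ge|K_1|\Lambda(\theta_1)+|K_2|\Lambda(\theta_2)$.
\end{enumerate}
\end{lem}
\begin{proof}
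(1) The left side comes from a Schur complement, so it suffices to treat a small
constant $\nu$. Then $Z_\theta$ depends only on the length of the interval, and
$Z_\theta([0,\ell+m],\nu)-Z_\theta([0,\ell],\nu)$ is nonincreasing in $\ell$.
By~\eqref{eq:Nnu} its limit is $mN_\nu(\theta u)\ge m\Lambda(\theta)$.

(2) By (1) and~\eqref{eq:Nnu},
$\ell\Lambda(\theta)\le z_\theta(\ell)\le\ell N_\nu(\theta u)+o(\ell)$ for each
$\nu>0$.

(3) Put $G_p=\nu e^{-2p}+De^{-2p}D^*$, so that
$Z_p(K,\nu)=k\int_Kp+\frac12\Av\log\det G_p$. We have $G_p\ge G_{p_i}$. Bound
the $K_1$-block from below using $G_{p_1}$, and its Schur complement using
$G_{p_2}$. This gives
\[
 Z_p(K,\nu)\ge Z_{\theta_1}(K_1,\nu)+Z_{\theta_2}(K,\nu)-Z_{\theta_2}(K_1,\nu),
\]
and (1) applies.
\end{proof}

Part (1) bounds the increments of a subadditive quantity from below, however
long the interval. It serves here the purpose that good times serve
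in~\cite{GK20}.

For a compact interval $I$ with $|I|>2w$, let $I^\circ$ be $I$ with length $w$
removed at each end. The equations of $I^\circ$ involve only sites of
$Q\times I$. For bounded functions $p$ on $I$ and $\sigma$ on $I^\circ$, define
\[
 L(p,\sigma)=\tfrac12\Av\log\det\big(e^{2p}+D^*e^{2\sigma}D\big)-k\int_{I^\circ}\sigma .
\]
Expanding in principal minors of $D^*e^{2\sigma}D$ shows that $L$ is
nondecreasing and convex in $p$. The identity $\det(1+A^*A)=\det(1+AA^*)$ gives
\begin{equation}\label{eq:L}
 L(p,\sigma)=k\int_{I\setminus I^\circ}p+Z_p\big(I^\circ,e^{2(p-\sigma)}\big).
\end{equation}

\section{Information in noisy measurements}\label{sec:info}

Profiles are Borel, and bounded on bounded parts of their domain
$\{p>-\infty\}$. A profile is \emph{finite} if its domain is bounded. For a
finite profile let $Y^p=e^pX+\zeta$ on the sites of $Q\times\{p>-\infty\}$,
where $\zeta$ is an independent standard Gaussian vector. Put
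$H_Q(p)=I(X;Y^p)$. As a function of $Q$ this mutual information is monotone,
subadditive and translation invariant, so we may define
\[
 H(p)=\lim_Q\frac{H_Q(p)}{|Q|},\qquad H(r\mid p)=H(r\vee p)-H(p),
\]
where $\vee$ is the maximum. For general profiles set
$H(r\mid p)=\sup_n\inf_{n'}H(r_n\mid p_{n'})$, where the subscript $n$ means
restriction to $[-n,n]$.

We use the formula of Guo, Shamai and Verd\'u~\cite{GSV05}. For a bounded random
vector $U$ and $Y_a=\sqrt a\,U+\zeta$,
\begin{equation}\label{eq:gsv}
 \frac{\mathrm d}{\mathrm da}I(U;Y_a)=\tfrac12\,\E\,\big|U-\E[U\mid Y_a]\big|^2,
\end{equation}
and the right side is nonincreasing in $a$.

\begin{lem}\label{lem:H}
\begin{enumerate}
\item $H(r\mid p)$ is nonnegative, nondecreasing in $r$, nonincreasing in $p$,
and invariant under translation of time. It vanishes if $r\le p$, and
\[
 H(r\vee r'\mid p)=H(r\mid p)+H(r'\mid p\vee r).
\]
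\item If $r$ is finite with domain $A$, then
$H(r\mid p)\le k\int_A(r-p)^+$ and $H(r)\le C\int_A(1+r^+)$.
\item $|H(P^m_s)-\eta_m(s)|\le Cm$.
\item The numbers
$h_q=\lim_\tau H(J^q_\tau)/\tau=\inf_\tau H(J^q_\tau)/\tau$ increase to $h$ as
$q\to\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) First let the profiles be finite, and let $W^2=(e^{2r}-e^{2p})^+$.
Precisions of independent Gaussian measurements add, so
\begin{equation}\label{eq:W}
 H_Q(r\vee p)-H_Q(p)=I(X;WX+\zeta'\mid Y^p)
\end{equation}
with a new noise $\zeta'$. This increases with $W$. It is the differential
entropy of $WX+\zeta'$ given $Y^p$, minus that of $\zeta'$, so for fixed $W$ it
decreases as $p$ increases. This proves monotonicity. The chain rule is
immediate. It extends by monotone limits, first in $p$, then in $r$, then
in $r'$.

(2) Treat one site at a time, conditioning only on its own earlier measurement.
The derivative in~\eqref{eq:gsv} is at most $k/(2a)$, and is also bounded.

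(3) and (4) Per site, the information in $e^qX_i+\zeta_i$ given
$\lfloor e^sX_i\rfloor$ is at most $ke^{2(q-s)}$, by~\eqref{eq:gsv}. Conversely,
consider the entropy of $\lfloor e^sX_i\rfloor$ given $e^qX_i+\zeta_i$. For
$q=s$ it is bounded, because the two integer parts differ by an integer vector
of bounded second moment. For fixed $s$ it tends to $0$ as $q\to\infty$, by
Fano's inequality, since the measurement converges to $X_i$ after rescaling.
These three facts give both statements; in (4) we use that $h$ is the limit of
the entropies of the partitions $\lfloor e^sX_0\rfloor$. The limit in $\tau$
exists by subadditivity.
\end{proof}

To \emph{reveal} a profile will mean to add it to the conditioning. By the chain
rule, this costs its conditional information.

\begin{lem}\label{lem:gauss}
Let $p\le r$ be finite profiles with domains in $I$, and fix $Q$. Let $X'$ be a
conditionally independent copy of $X$ given $Y^p$, and let $V=X-X'$ on the sites
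of $Q\times I$. Then $H_Q(r)-H_Q(p)\le\frac12\E|WV|^2$. For any positive
definite matrix $M=M(X',\omega)$, bounded with bounded inverse,
\[
 H_Q(r)-H_Q(p)\le\tfrac12\,\E\big[\log\det(M+W^2)-\log\det M+\langle V,MV\rangle\big].
\]
Moreover $\E|V_i|^a\le Ce^{-ap(t)}$ for a site $i$ of time $t$ and $1\le a\le4$.
\end{lem}
\begin{proof}
Conditioning also on $X'$ does not change~\eqref{eq:W}. A conditional mutual
information is at most the mean relative entropy of the output with respect to
any law depending only on the conditioning. Take the Gaussian law with mean
$WX'$ and a covariance $\Sigma\ge1$. The bound is
\[
 \tfrac12\,\E\big[\log\det\Sigma+\langle WV,\Sigma^{-1}WV\rangle\big].
\]
The choice $\Sigma=1$ gives the first claim. For the second take
$\Sigma=1+WM^{-1}W$, which satisfies $W\Sigma^{-1}W\le M$ and
$\det\Sigma=\det(M+W^2)/\det M$. Finally, $(X',Y^p)$ has the law of $(X,Y^p)$,
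so $e^{p(t)}V_i$ is a difference of two standard Gaussian vectors.
\end{proof}

\section{Comparison of information with determinants}\label{sec:comp}

The next lemma is where the regularity of $f$ is used.

\begin{lem}\label{lem:comp}
Let $p_0\le p\le r$ be bounded on $I$, with $p_0$ Lipschitz. Put
$\sigma=(1+\alpha/2)p_0$. For every $\beta\ge0$,
\[
 H(r\mid p)\le L(r,\sigma)-L(p-\beta,\sigma)+3e^{-2\beta}H(p\mid p-1)+C\int_Ie^{-\alpha p_0}.
\]
The constant $C$ depends only on the equation, the bound on $X$ and the
Lipschitz constant of $p_0$.
\end{lem}
\begin{proof}
Apply Lemma~\ref{lem:gauss} with $M=e^{2(p-\beta)}+D^*e^{2\sigma}D$, where $D$
is evaluated at $X'$. Since $M+W^2\le e^{2r}+D^*e^{2\sigma}D$, the determinants
contribute at most the first two terms.

Next, $\frac12\E|e^pV|^2$ is the mean square error in estimating $e^pX$ from
$Y^p$. Integrating~\eqref{eq:gsv} over $[e^{-2},1]$ bounds it by
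$3(H_Q(p)-H_Q(p-1))$. This gives the third term.

Both $X$ and $X'$ solve~\eqref{eq:eq}, so
$|(DV)_i|\le C\sum_{j\in S}|V_{i+j}|^{1+\alpha}$. For an equation of time $t$ we
get $e^{2\sigma(t)}\E|(DV)_i|^2\le Ce^{-\alpha p_0(t)}$. This gives the last
term.
\end{proof}

\begin{lem}\label{lem:slab}
For every $m$, $\limsup_{s\to\infty}H(P^m_s)/s\le2kw$.
\end{lem}
\begin{proof}
We may assume $m>w$. Use Lemma~\ref{lem:comp} with $p_0=p=s$, $r=s+c$ and
$\beta=0$. As $s\to\infty$, both terms $Z$ from~\eqref{eq:L} tend to the finite
number $z_0(2m-2w)$. Thus
$\limsup_sH(P^m_{s+c}\mid P^m_s)\le2kwc+6km$. Sum over $s\in c\mathbb N$, and
then let $c\to\infty$.
\end{proof}

We now estimate the cost of raising a tent above a line. For a function $\phi$
on an interval, write $\phi_{T,y}(t)=y+T\phi(t/T)$.

\begin{prop}\label{prop:tent}
Let $a,b,c>0$, and let $\phi$ be positive and affine on $[-a,b]$, with slope
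$-\theta$. Let $\psi$ be affine on $[-a,0]$ and on $[0,b]$, equal to $\phi$ at
$-a$ and $b$, and equal to $\phi+c$ at $0$. Then
\[
 \limsup_{T\to\infty}\ \sup_{y\ge0}\frac{H(\psi_{T,y}\mid\phi_{T,y})}T
 \le\int\min\big(c-a(\theta-\lambda),\,c-b(\lambda-\theta)\big)^+\dd\rho(\lambda).
\]
\end{prop}
\begin{proof}
Since $\rho=\Lambda''$, the right side equals $\Psi(c)-\Psi(0)$, where
\[
 \Psi(x)=a\Lambda(\theta-x/a)+b\Lambda(\theta+x/b).
\]
Raise the tent in finitely many steps of height at most
$\frac\alpha4\min\phi$. Let $p\le r$ be the rescaled profiles of two consecutive
tents, of heights $x<x'$. Apply Lemma~\ref{lem:comp} with $p_0=p$ and
$\beta=\log T$. Its last two terms tend to $0$, by Lemma~\ref{lem:H}(2). The
boundary integrals in~\eqref{eq:L} differ by $O(\log T)$. By
Lemma~\ref{lem:Z}(3), the term $Z$ for $p-\beta$ is at least $T\Psi(x)-O(1)$.

For $r$, the noise $e^{2(r-\sigma)}$ tends uniformly to $0$. Cut $I^\circ$ into
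intervals of a fixed length $\ell$ at distance more than $w$ from the corner,
and a remainder of bounded length. Fischer's inequality and
Lemma~\ref{lem:Z}(2), with $T\to\infty$ and then $\ell\to\infty$, bound the term
$Z$ by $T\Psi(x')+o(T)$. All the estimates are uniform in $y$. It remains to add
up the steps.
\end{proof}

The error $o(T)$ is proportional to the length of the interval. In the next
estimate the error does not depend on the length, so the estimate can be
iterated.

\begin{prop}\label{prop:line}
Let $\theta\ne0$ with $\rho\{\theta\}=0$, and let $\eps>0$. There are $m,c,q>0$
with the following property. Let $p\ge q$ be affine with slope $-\theta$ on a
compact interval $I$, and let $E$ be the set of points of $I$ within distance
$m$ of its ends. Then
\[
 H(p+c\mid p+c\,1_E)\le\eps c .
\]
\end{prop}
\begin{proof}
We choose $\eta$ small, and then $m$, $c$ and $q$ large, in this order. We may
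assume $|I|>2m$, since otherwise $E=I$. Put
\[
 \beta=\eps c,\quad\sigma=(1+\alpha/2)p,\quad\nu=e^{-2\beta-\alpha p},\quad
 p^\sharp=p+c1_E,\quad\Phi(x)=L(p-\beta+x1_E,\sigma).
\]

\emph{Step 1: raising the ends.} We claim that
\begin{equation}\label{eq:ends}
 \Phi(c)-\Phi(0)\ge(2kw-\eps)c.
\end{equation}
Let $m_0=m-w$, and let $I_0$ be $I$ with length $m_0$ removed at each end. Write
$A=k\int_{I\setminus I^\circ}(p-\beta)+Z_\theta(I_0^\circ,\nu)$.
By~\eqref{eq:L} and Lemma~\ref{lem:Z}(1),
\[
 \Phi(0)\ge A+2m_0\Lambda(\theta).
\]
The profile $\hat p=p-\beta-\eta\operatorname{dist}(\cdot,I_0)$ lies above
$p-\beta-\eta m_01_E$. Its three slopes are $-(\theta-\eta)$, $-\theta$ and
$-(\theta+\eta)$. Apply Fischer's inequality, cutting at distance $w$ on both
sides of each corner. The noise is at most $e^{-\alpha q}$, so for $q$ large
\[
 \Phi(-\eta m_0)\le L(\hat p,\sigma)
 \le A-2kw\eta m_0+z_{\theta-\eta}(m_0-2w)+z_{\theta+\eta}(m_0-2w)+C,
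\]
with $C$ independent of $m,c,q,I$. As $\Lambda$ is differentiable at $\theta$,
we can choose $\eta$ with
$\Lambda(\theta-\eta)+\Lambda(\theta+\eta)-2\Lambda(\theta)\le\eps\eta/2$. For
$m$ large, Lemma~\ref{lem:Z}(2) gives
$\Phi(0)-\Phi(-\eta m_0)\ge(2kw-\eps)\eta m_0$. Convexity of $\Phi$
yields~\eqref{eq:ends}.

\emph{Step 2: raising everything.} We claim that
\begin{equation}\label{eq:all}
 L(p+c,\sigma)-\Phi(0)\le2kw(\beta+c)+\eps c.
\end{equation}
By~\eqref{eq:L}, we must show that multiplying the noise by $e^{2(\beta+c)}$
increases $Z_\theta(I^\circ,\nu)$ by at most $\eps c$. Extend $p$ affinely to
$\R$. Then this multiplication is a translation of time:
$e^{2(\beta+c)}\nu(t)=\nu(t+j)$, where $j=2(\beta+c)/(\alpha\theta)$. By
stationarity, the new value is $Z_\theta(I^\circ+j,\nu)$. Let $\tilde K$ be the
convex hull of $I^\circ$ and $I^\circ+j$. Lemma~\ref{lem:Z}(1) and Fischer's
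inequality give
\[
 Z_\theta(I^\circ+j,\nu)+|j|\Lambda(\theta)\le Z_\theta(\tilde K,\nu)
 \le Z_\theta(I^\circ,\nu)+Z_\theta(\tilde K\setminus I^\circ,\nu).
\]
The interval $\tilde K\setminus I^\circ$ has length $|j|$, and
$\nu\le e^{2c-\alpha q}$ on it. For $q$ large the increase is therefore at most
$z_\theta(|j|)-|j|\Lambda(\theta)+1=o(c)$. This proves~\eqref{eq:all}.

\emph{Step 3: the remaining error.} Let $\Gamma$ be the supremum of
$H(p+c\mid p^\sharp)$ over all $p$ as in the statement with $|I|\le\ell$. It is
at most $kc\ell$, hence finite. The set where $p-c<q$ has length at most
$c/|\theta|$. On the rest of $I$, the definition of $\Gamma$ applies to $p-c$
once its ends are raised. With Lemma~\ref{lem:H}(2) this gives
\[
 H(p^\sharp\mid p^\sharp-1)\le2km+H(p\mid p-c)\le2km+kc^2/|\theta|+2kmc+\Gamma.
\]
Also $C\int_Ie^{-\alpha p}\le1$ for $q$ large. Now Lemma~\ref{lem:comp},
\eqref{eq:ends} and~\eqref{eq:all} show that
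\[
 \Gamma\le(2kw+2)\eps c+1+3e^{-2\eps c}\big(2km+kc^2/|\theta|+2kmc+\Gamma\big).
\]
For $c$ large we get $\Gamma\le(2kw+3)\eps c$, whatever $\ell$ is. Renaming
$\eps$ finishes the proof.
\end{proof}

\section{Partial entropies}\label{sec:partial}

Let $\Theta$ be the set of $\theta>0$ which are not atoms of $\rho$. In this
section $\theta\in\Theta$, and we write $g=g^+$ and $R_\tau=R^\theta_\tau$. The
profiles $R_\tau$ increase with $\tau$ and are translates of each other, so
\begin{equation}\label{eq:add}
 H(R_\tau\mid R_{\tau_1})=(\tau-\tau_1)g(\theta)\qquad(\tau_1<\tau).
\end{equation}

Proposition~\ref{prop:line}, used on $[a,\tau-q/\theta]$ with $l=c/\theta$,
gives the following \emph{sliding step} after enlarging $m$. For every $\eps>0$
there are $l,m>0$ such that, for all $a\le\tau$, if we know
\[
 R_\tau\text{ on }[a,\infty)\qquad\text{and}\qquad
 R_{\tau+l}\text{ on }[a,a+m]\cup[\tau-m,\infty),
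\]
then revealing $R_{\tau+l}$ on $[a,\infty)$ costs at most $\eps l$.

\begin{lem}\label{lem:ray}
For every $\eps>0$ and all large $q$, as $\tau\to\infty$,
\begin{gather}
 H(R_\tau\mid R_0\vee J^q_\tau)\le\eps\tau+o(\tau),\label{eq:fill}\\
 (g(\theta)-\eps)\tau-o(\tau)\le H(J^q_\tau\mid R_0)\le g(\theta)\tau+O(1).\label{eq:rate}
\end{gather}
The function $g$ is finite, nonincreasing on $\Theta$, and at most $h$.
\end{lem}
\begin{proof}
Take $l,m$ from the sliding step, and $q\ge\theta(m+l)$. We bound the cost of
$R_\tau$ on $[a,\infty)$, uniformly as $a\to-\infty$. Choose $b$ with
$\int(2\theta-b|\lambda-\theta|)^+\dd\rho\le\eps$, and let $a\le-2b\tau$. By
Proposition~\ref{prop:tent}, raising above $R_0$ a tent of height $2\theta\tau$
and half-width $b\tau$, centred at $a$, costs at most $\eps\tau+o(\tau)$. For
$\tau$ large this reveals $R_{\tau+l}$ on $[a,a+m]$. Next extend $J^q_\tau$ to
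$[-m,\tau+l]$, at cost $O(1)$. We can now make $\lceil\tau/l\rceil$ sliding
steps starting from $R_0$. This proves~\eqref{eq:fill}, with $2\eps$ for $\eps$.

The lower bound in~\eqref{eq:rate} follows from~\eqref{eq:add}
and~\eqref{eq:fill}. It shows that $g(\theta)\le h_q+\eps<\infty$. The upper
bound holds since $J^q_\tau\le R_{\tau+q/\theta}$. Finally $R_0^\theta$
increases with $\theta$, so~\eqref{eq:rate} shows that $g$ is nonincreasing.
\end{proof}

In the next lemma one precise measurement replaces the infinite past.

\begin{lem}\label{lem:tri}
Let $\Delta_\tau$ be the restriction of $R_\tau$ to $[0,\tau]$. For every
$\eps>0$ and all large $m$ and $q$, there is $C$ such that for
$0\le\tau_1\le\tau$,
\[
 H(\Delta_\tau\vee J^q_\tau\mid P^m_{\theta\tau}\vee J^q_{\tau_1})
 \le g(\theta)(\tau-\tau_1)+\eps\tau+C.
\]
\end{lem}
\begin{proof}
By monotonicity it suffices to take $l,m$ from the sliding step and any
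$q\ge\theta(m+l)$. Reveal $R_{\tau+l}$ on $[0,m]$, at cost $O(1)$. For
$j=0,l,2l,\ldots<\tau$, pass from $\Delta_j$ to $\Delta_{j+l}$ as follows:
reveal the restriction $U_j$ of $R_{j+l}$ to $[j-m,\infty)$, and then make a
sliding step with $a=0$.

If $m\le j\le\tau_1-l$, then $U_j\le J^q_{\tau_1}$ is already known. In general
$U_j$ is a translate of the finite profile $U_0$, and
$H(U_0\mid R_0)\le lg(\theta)$. By the definition of conditioning on an infinite
profile, there is $b$ such that $U_0$ costs at most $l(g(\theta)+\eps)$ given
only $R_0$ on $[-b,0]$. So $U_j$ costs at most this amount when $j\ge b$. The
boundedly many remaining $U_j$ cost $O(1)$. Finally, $J^q_\tau$ exceeds
$\Delta_\tau$ only on an interval of length at most $q/\theta$. Adding the costs
gives the claim, with $2\eps$ for $\eps$.
\end{proof}

Take $\tau_1=0$ and add the cost of $P^m_{\theta\tau}$, given by
Lemma~\ref{lem:slab}. With Lemma~\ref{lem:H}(4) we get
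\begin{equation}\label{eq:h}
 g(\theta)\le h\le g(\theta)+2kw\theta,\qquad
 \limsup_{\tau\to\infty}\frac{H(\Delta_\tau)}\tau\le h+2kw\theta.
\end{equation}
In particular $h=g(0+)<\infty$.

\begin{lem}\label{lem:predict}
Let $0\le v_0<1/\theta$ and $\eps>0$. For all large $m$ and $q$,
\[
 \limsup_{s\to\infty}\frac1sH(J^q_{s/\theta}\mid P^m_s\vee J^q_{v_0s})
 \le\int_{v_0}^{1/\theta}g(1/v)\dd v+\eps .
\]
\end{lem}
\begin{proof}
Take a fine subdivision $v_0<v_1<\dots<v_n=1/\theta$ with $1/v_i\in\Theta$ for
$i\ge1$. Apply Lemma~\ref{lem:tri} with rate $1/v_i$, $\tau=v_is$ and
$\tau_1=v_{i-1}s$. The sum over $i$ gives a Riemann sum for the bounded monotone
function $g(1/v)$, up to an arbitrarily small error.
\end{proof}

\section{The entropy and dimension formulas}\label{sec:main}

Put $h^+=\lim_{\theta\to\infty}g(\theta)$, and define a locally finite measure
$\gamma$ on $(0,\infty)$ by $\lambda\dd\gamma(\lambda)=-\mathrm dg(\lambda)$.
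Let $\Theta_0\subset\Theta$ be the set of continuity points of $g$. Its
complement in $(0,\infty)$ is countable. For $\theta\in\Theta_0$,
\begin{equation}\label{eq:g}
 g(\theta)=h^++\int_{(\theta,\infty)}\lambda\dd\gamma=h-\int_{(0,\theta)}\lambda\dd\gamma .
\end{equation}
Replacing $u$ by $-u$ reflects $\rho$. The same construction for $-u$ defines
$h^-$ and, after reflection, $\gamma$ on $(-\infty,0)$. We must identify
$\gamma$ with the partial dimensions.

\begin{lem}\label{lem:lower}
For $\theta\in\Theta_0$ and $0\le v_0<1/\theta$,
\[
 \lim_{m\to\infty}\liminf_{s\to\infty}\frac1sH(P^m_s\mid R^\theta_{v_0s})
 \ge\int_{(\theta,\infty)}(1-v_0\lambda)^+\dd\gamma(\lambda).
\]
\end{lem}
\begin{proof}
Put $\tau=s/\theta$ and $\tau_1=v_0s$. Given $R_{\tau_1}$, the profile
$J^q_{\tau_1}$ costs $O(1)$. So~\eqref{eq:add} and the chain rule give
\[
 (\tau-\tau_1)g(\theta)\le H(P^m_s\mid R_{\tau_1})
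 +H(J^q_\tau\mid P^m_s\vee J^q_{\tau_1})+H(R_\tau\mid R_0\vee J^q_\tau)+O(1).
\]
By Lemma~\ref{lem:predict} and~\eqref{eq:fill}, the limit in the statement is at
least $\int_{v_0}^{1/\theta}(g(\theta)-g(1/v))\dd v$. By~\eqref{eq:g} and
Fubini's theorem, this is the stated integral.
\end{proof}

\begin{lem}\label{lem:upper}
Let $\theta\in\Theta_0$ and fix $m$. For profiles $r_s\le s$ with domain in
$(-\infty,m]$,
\[
 \limsup_{s\to\infty}\frac1sH(r_s\mid R_0^\theta)\le\gamma(\theta,\infty).
\]
\end{lem}
\begin{proof}
Take $\theta=\theta_0<\dots<\theta_n$ in $\Theta_0$. Fix $i<n$ and write
\[
 U=R_0^{\theta_i}\le U'=R_0^{\theta_{i+1}},\qquad
 \tau=s/\theta_i+m,\qquad J=J^q_\tau .
\]
The chain rule gives
\begin{align*}
 H(r_s\mid U)+H(J\mid U\vee r_s)&=H(J\mid U)+H(r_s\mid U\vee J),\\
 H(r_s\mid U')+H(J\mid U'\vee r_s)&\ge H(J\mid U').
\end{align*}
Subtracting, and using $H(J\mid U\vee r_s)\ge H(J\mid U'\vee r_s)$, we get
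\[
 H(r_s\mid U)-H(r_s\mid U')\le H(J\mid U)-H(J\mid U')+H(r_s\mid U\vee J).
\]
Since $r_s\le R^{\theta_i}_\tau$, Lemma~\ref{lem:ray} bounds the left side by
$s\,(g(\theta_i)-g(\theta_{i+1}))/\theta_i+o(s)$. Also
$H(r_s\mid R_0^{\theta_n})\le(s/\theta_n+m)h$ by~\eqref{eq:add}. After summing
over $i$, the upper limit in the statement is at most
\[
 \gamma(\theta,\infty)\max_i\frac{\theta_{i+1}}{\theta_i}+\frac h{\theta_n}.
\]
Let the ratios tend to $1$ and $\theta_n$ to infinity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LY}]
We first show $\gamma\le\rho$. Let $\theta\in\Theta_0$ and $0<b<v_0<1/\theta$.
Apply Proposition~\ref{prop:tent} with $T=s$, $y=0$, $c=1-\theta v_0$ and
$\phi(v)=\theta(v_0-v)$ on $[-a,b]$. The base of the tent is part of
$R^\theta_{v_0s}$. Its apex has height $s$ at time $0$, so given the tent,
$P^m_s$ costs $O(1)$. Letting $a\to\infty$ and $b\to v_0$ gives
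\[
 \limsup_{s\to\infty}\frac1sH(P^m_s\mid R^\theta_{v_0s})
 \le\int_{(\theta,\infty)}(1-v_0\lambda)^+\dd\rho(\lambda).
\]
Compare this with Lemma~\ref{lem:lower}, writing $1/v_0=\theta+\eta$. For every
$\eta>0$ and almost every $\theta>0$,
\[
 \frac2{\eta^2}\int_{(\theta,\theta+\eta)}(\theta+\eta-\lambda)\dd(\rho-\gamma)(\lambda)\ge0.
\]
As a function of $\theta$, this is the convolution of $\rho-\gamma$ with an
approximate identity. Letting $\eta\to0$ gives $\gamma\le\rho$ on $(0,\infty)$.

Consequently $\gamma$ has no atom in $\Theta$, and $\Theta_0=\Theta$.
Lemma~\ref{lem:lower} with $v_0=0$ and Lemma~\ref{lem:upper} show that
$\delta^+(\theta)=\gamma(\theta,\infty)$. The formulas for $g^+$ and $h$
follow from~\eqref{eq:g}. The same argument applies to $-u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ER}]
By Lemma~\ref{lem:H}(3) we may replace $\eta_m(s)$ by $H(P)$, where $P=P^m_s$.
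Let $\theta>0$ with $\rho\{\theta,-\theta\}=0$, and put $\tau=s/\theta$.

\emph{Lower bound.} Let $J^+=J^q_\tau$ and let $J^-$ be its reflection in time.
Then
\[
 2\tau h_q\le H(J^+\vee J^-)\le H(P)+H(J^+\mid P)+H(J^-\mid P).
\]
Apply Lemma~\ref{lem:predict} with $v_0=0$, for $u$ and for $-u$. With
\eqref{eq:g} this gives
\[
 \underline{\dim}_u\ge\sum_\pm\int_0^{1/\theta}\big(h-g^\pm(1/v)\big)\dd v
 =\int\min(1,|\lambda|/\theta)\dd\gamma .
\]
Now let $\theta\to0$.

\emph{Upper bound.} Let $T^+=\Delta_\tau\vee P$ and let $T^-$ be its reflection.
Since $P\le T^\pm$,
\begin{equation}\label{eq:split}
 H(T^+\vee T^-)\ge H(P)+H(T^-\mid T^+)+H(T^+\mid T^-).
\end{equation}
For every $q$ we have $T^+\ge J^q_{\tau-q/\theta}$ when $s$ is large.
So~\eqref{eq:rate} and Lemma~\ref{lem:upper} give
\begin{align*}
 H(T^+\mid T^-)&\ge H(T^+\mid R_0^\theta)-H(T^-\mid R_0^\theta)\\
 &\ge\tau g^+(\theta)-s\gamma(\theta,\infty)-o(s)
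 \ \ge\ \tau h-s\gamma(0,\infty)-o(s).
\end{align*}
The last step uses $h-g^+(\theta)\le\theta\gamma(0,\theta)$. The symmetric bound
holds for $H(T^-\mid T^+)$.

It remains to bound the left side of~\eqref{eq:split}. Let $\eta\in\Theta$ be
small. The constant profile $\eta^2\tau$ on $[-\tau,\tau]$ lies below a
translate of the triangle $\Delta_{(2+\eta)\tau}$ of rate $\eta$.
By~\eqref{eq:h} it costs at most $(h+2kw\eta)(2+\eta)\tau+o(\tau)$. On top of it
raise a tent of height $s$. This tent dominates $T^+\vee T^-$ for large $s$. By
Proposition~\ref{prop:tent} it costs at most
\[
 \tau\int(\theta-|\lambda|)^+\dd\rho+o(\tau)\le s\rho(-\theta,\theta)+o(s).
\]
Since $\eta$ is arbitrary,
$H(T^+\vee T^-)\le2\tau h+s\rho(-\theta,\theta)+o(s)$. The terms $2\tau h$
cancel in~\eqref{eq:split}, leaving
\[
 \limsup_{s\to\infty}H(P)/s\le\gamma(\R\setminus\{0\})+\rho(-\theta,\theta).
\]
Let $\theta\to0$.
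\end{proof}

\section{Recursions and coupled map lattices}\label{sec:rec}

\begin{lem}\label{lem:fold}
Suppose that almost surely $X_i=F((X_{i+j})_{j\in S'})$ for all $i$, where $F$
is Lipschitz, $S'$ is finite, and $\langle u,j\rangle<0$ on $S'$. Then $h^+=0$.
\end{lem}
\begin{proof}
Let $w'=\max_{j\in S'}|j|$, and let $p$ be the restriction of $R_0^\theta$ to
$[-n-w',-n]$. Fix $\tau$ and $q$. Iterating the recursion $O(n)$ times expresses
a site of time in $[0,\tau]$ through sites measured by $p$, at distance $O(n)$.
In the notation of Lemma~\ref{lem:gauss}, Minkowski's inequality gives
$\E|V_i|^2\le C_\tau e^{2(C-\theta)n}$ for such a site, with $C$ independent of
$\theta$ and $\tau$. Sites near the boundary of $Q$ are exceptions, but they are
negligible as $Q$ grows. The first bound of Lemma~\ref{lem:gauss}, with
$n\to\infty$, shows that $H(J^q_\tau\mid R_0^\theta)=0$ for $\theta>C$.
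By~\eqref{eq:rate}, $g^+(\theta)=0$ for large $\theta\in\Theta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:LSW}]
Order the sites by time. The compression $D_B$ is triangular with unit diagonal,
and $(DD^*)_B\ge D_BD_B^*$. So $N(0)\ge0$ by~\eqref{eq:Nnu}. For
$u\in\mathcal C$, the operator $D_{\theta u}$ tends to the identity in norm as
$\theta\to\infty$. Hence the convex function $\Lambda$ tends to $0$, and
$\Lambda(\theta)=\int(\lambda-\theta)^+\dd\rho$. Lemma~\ref{lem:fold}
and~\eqref{eq:LY} give
\[
 N(0)-h=\int_{(0,\infty)}\lambda\dd(\rho-\gamma)\ge0.
\]
This vanishes exactly when $\gamma(0,\infty)=\rho(0,\infty)$, and the left side
does not depend on $u$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:KY}]
Let $\tilde\gamma\le\rho$ be $\gamma$ together with the atom of $\rho$ at $0$.
Its mass $v$ is at least $\overline{\dim}_u$, by Theorem~\ref{thm:ER}. Since
$h^+=0$, formula~\eqref{eq:LY} gives $\int\lambda\dd\tilde\gamma=h^-\ge0$. Among
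measures of mass $v$ below $\rho$, the largest first moment is
$\int_0^v\lambda(v')\dd v'$, which is therefore nonnegative.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:signal}]
The equation is a recursion in $n$, so $N(0)>-\infty$. It can also be solved for
$X_{n,j+1}$ and for $X_{n,j-1}$. Lemma~\ref{lem:fold} thus applies to $u$ and to
$-u$, and $h^+=h^-=0$. By~\eqref{eq:LY}, $h>0$ if and only if $\gamma\ne0$.
Theorem~\ref{thm:ER} gives both claims.
\end{proof}

\begin{thebibliography}{OHK00}

\bibitem[BPS99]{BPS99} L. Barreira, Ya. Pesin, J. Schmeling, Dimension and
product structure of hyperbolic measures. Ann. of Math. 149 (1999).

\bibitem[BY17]{BY17} A. Blumenthal, L.-S. Young, Entropy, volume growth and SRB
measures for Banach space mappings. Invent. Math. 207 (2017).

\bibitem[BHL21]{BHL21} L. Bowen, B. Hayes, Y. Lin, A multiplicative ergodic
theorem for von Neumann algebra valued cocycles. Comm. Math. Phys. 384 (2021).

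\bibitem[D06]{D06} C. Deninger, Fuglede--Kadison determinants and entropy for
actions of discrete amenable groups. J. Amer. Math. Soc. 19 (2006).

\bibitem[D11]{D11} C. Deninger, Determinants on von Neumann algebras, Mahler
measures and Ljapunov exponents. J. Reine Angew. Math. 651 (2011).

\bibitem[ER85]{ER85} J.-P. Eckmann, D. Ruelle, Ergodic theory of chaos and
strange attractors. Rev. Modern Phys. 57 (1985).

\bibitem[GK20]{GK20} S. Gou\"ezel, A. Karlsson, Subadditive and multiplicative
ergodic theorems. J. Eur. Math. Soc. 22 (2020).

\bibitem[G89]{G89} P. Grassberger, Information content and predictability of
lumped and distributed dynamical systems. Phys. Scripta 40 (1989).

\bibitem[GSV05]{GSV05} D. Guo, S. Shamai, S. Verd\'u, Mutual information and
minimum mean-square error in Gaussian channels. IEEE Trans. Inform. Theory 51
(2005).

\bibitem[J16]{J16} K. Jung, The rank theorem and $L^2$-invariants in free
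entropy: global upper bounds. Preprint, 2016.

\bibitem[LY85]{LY85} F. Ledrappier, L.-S. Young, The metric entropy of
diffeomorphisms I, II. Ann. of Math. 122 (1985).

\bibitem[LPT97]{LPT97} S. Lepri, A. Politi, A. Torcini, Entropy potential and
Lyapunov exponents. Chaos 7 (1997); arXiv:chao-dyn/9706004.

\bibitem[LT14]{LT14} H. Li, A. Thom, Entropy, determinants, and $L^2$-torsion.
J. Amer. Math. Soc. 27 (2014).

\bibitem[LS13]{LS13} Z. Li, L. Shu, The metric entropy of random dynamical
systems in a Hilbert space: characterization of invariant measures satisfying
Pesin's entropy formula. Discrete Contin. Dyn. Syst. 33 (2013).

\bibitem[LSW90]{LSW90} D. Lind, K. Schmidt, T. Ward, Mahler measure and entropy
for commuting automorphisms of compact groups. Invent. Math. 101 (1990).

\bibitem[OHK00]{OHK00} E. Olbrich, R. Hegger, H. Kantz, Local estimates for
entropy densities in coupled map lattices. Phys. Rev. Lett. 84 (2000);
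arXiv:nlin/0001002.

\bibitem[PR04]{PR04} M. Passare, H. Rullg{\aa}rd, Amoebas, Monge--Amp\`ere
measures, and triangulations of the Newton polytope. Duke Math. J. 121 (2004).

\bibitem[QX08]{QX08} M. Qian, J.-S. Xie, Entropy formula for endomorphisms:
relations between entropy, exponents and dimension. Discrete Contin. Dyn. Syst.
21 (2008).

\bibitem[R82a]{R82a} D. Ruelle, Characteristic exponents and invariant manifolds
in Hilbert space. Ann. of Math. 115 (1982).

\bibitem[R82b]{R82b} D. Ruelle, Large volume limit of the distribution of
characteristic exponents in turbulence. Comm. Math. Phys. 87 (1982).

\bibitem[S10]{S10} L. Shu, Dimension theory for invariant measures of
endomorphisms. Comm. Math. Phys. 298 (2010).

\bibitem[SC82]{SC82} Ya. G. Sinai, N. I. Chernov, Entropy of a gas of hard
spheres with respect to the group of space-time translations. Trudy Sem.
Petrovsk. 8 (1982).

\bibitem[T26]{T26} Y. Tong, Ledrappier--Young entropy formula for $C^1$
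diffeomorphisms with dominated splitting, Part 3: full formula with arbitrary
multiplicities. arXiv:2610.31086.

\end{thebibliography}
\end{document}
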